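# Unique ergodicity for a stochastic nonlinear Schrödinger equation on surfaces, with arbitrary damping and noise of any rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing Schrödinger equation of any odd degree on a closed surface, with zero-order damping and smooth additive noise, white in time. For every positive damping we prove that the invariant measure is unique, is carried by smooth functions, and attracts all finite-energy data at a stretched exponential rate. For an open and dense set of metrics this holds for every noise whose profiles are not all critical along one complete geodesic. If the curvature is moreover negative, it holds for every noise which is not constant in space. On an arbitrary closed surface it holds for one real Brownian motion with a generic profile. The proof shows that the Hörmander brackets generate the Gauss curvature, and derives unique continuation from stationarity.

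## 1. Introduction

Let $M$ be a smooth, closed, connected Riemannian surface. This paper concerns the equation

$$du=\big[i\Delta u-i|u|^{\alpha-1}u-\beta u\big]\,dt+d\zeta,\qquad \zeta(t)=\sum_j b_jW_j(t).\tag{1.1}$$

Here $\beta>0$ is the damping, the profiles $b_j$ are smooth complex functions, and the $W_j$ are independent real Brownian motions. The sum may have a single term.

Equation (1.1) describes dispersive waves which gain energy from a random source and lose it by friction. Uniqueness of the invariant measure means that their long-time statistics do not depend on the initial state. The friction has no smoothing effect, and for small $\beta$ it does not dominate the nonlinearity.

Brzeźniak, Ferrario and Zanella [BFZ1] proved that invariant measures exist for every $\beta>0$, and left uniqueness open for additive noise. The later results fall into two groups.

- **Large damping.** On $\mathbb R^d$, uniqueness [BFZ2] and polynomial mixing [NS] hold with no nondegeneracy of the noise.
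- **Arbitrary damping.** Debussche and Odasso [DO] had treated an interval with many forced modes. Nersesyan and Pan [NP] treat the whole space, and Chen, Xiang and Zhang [CXZ] a bounded noise on two Fourier modes in dimension one. The closest work is by Liu, Lu and Shi [LLS]. They prove polynomial mixing for the cubic equation on $\mathbb T^3$ when iterated products of the profiles span a dense subspace. A single profile never has this saturation property.

Our aim is to allow arbitrary damping and essentially arbitrary noise together. For example, on a generic surface it suffices to force any one nonconstant eigenfunction. On a generic negatively curved surface it suffices to force any one bump function, however small its support. We are not aware of earlier results of this kind.

The proof has two new ingredients.

1. The brackets of the drift with one profile $b$ contain a pointwise action of $\mathfrak{sl}(2,\mathbb R)$. Its Casimir element separates the Laplacian from the nonlinearity, and a Bochner identity then produces the curvature. A covector missed by the noise must therefore vanish on $\{db\ne0\}$.
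2. To conclude that it vanishes everywhere we need unique continuation with a potential which is rough in time. We show that the solutions violating it form a finite-dimensional space. By stationarity this space is determined by the past, and the independent future then forces it to be trivial.

The other ideas have precedents. Correcting a compact part of the dynamics by a shift of the noise comes from [HM, KNS] and, for dispersive equations, from [CXZ, LL, LLS]. The use of a negative mean logarithmic multiplier is from [LLS]. Pathwise differentiation of brackets follows [MP, FS]. Finite dimensionality of invisible solutions is the compactness step of [BLR], and the comparison of past and future is in the spirit of [Le]. Generic geometry was used for the control of fluids in [AS].

Sections 2 and 3 contain the assumptions and the results. Section 4 studies the linearized equation, and Section 5 constructs a smooth invariant measure. The two new ingredients are in Sections 6 and 7. Section 8 proves mixing, and Appendix A proves the genericity statements.

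## 2. Mathematical setting and assumptions

All function spaces are regarded as real vector spaces. We write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, and $\|\cdot\|$ for the $L^2$ norm. We set $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_{H^s}=\|\Lambda^sf\|$. The Gauss curvature is $K$. Finally,

$$F(u)=|u|^{\alpha-1}u,\qquad X(u)=i\Delta u-iF(u)-\beta u,$$
$$\mathcal V(u)=1+\|u\|^2+\tfrac12\|\nabla u\|^2+\tfrac1{\alpha+1}\|u\|_{L^{\alpha+1}}^{\alpha+1}.$$

### 2.1. Assumptions on the nonlinear and stochastic terms

**Assumption 2.1.** The exponent $\alpha\ge3$ is an odd integer, and $\sum_j\|b_j\|_{H^s}^2<\infty$ for all $s$.

### 2.2. Assumptions on the geometry

**Assumption 2.2.** There is a set $\mathcal I$ of indices with the following properties.

(i) For each $j\in\mathcal I$, the functions $\Delta^kK$ and $\Delta^k|b_j|^2$, $k\ge0$, together separate the points of a subset of $M$ of full measure.

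(ii) Put $\omega=\bigcup_{j\in\mathcal I}\{db_j\neq0\}$. There is a function $\varepsilon(\lambda)$, tending to $0$ as $\lambda\to+\infty$, such that for large $\lambda$

$$\|f\|\le\varepsilon(\lambda)\|(\Delta+\lambda)f\|\qquad\text{for all }f\in H^2\text{ vanishing on }\omega.\tag{2.1}$$

**Remark 2.3.** Condition (ii) implies $\omega\ne\emptyset$. It holds in each of the following cases.

(a) $M\setminus\omega$ has measure zero. This is trivial.

(b) Every complete geodesic meets $\omega$. Then, for large $\lambda$,
$$\|f\|\le C\|f\|_{L^2(\omega)}+C\lambda^{-1/2}\|(\Delta+\lambda)f\|.$$
This follows from the invariance of semiclassical measures; see [BZ] and [Zw, Chapter 5].

(c) $K<0$ and $\omega\neq\emptyset$. Then the same inequality holds with $\lambda^{-1/2}\log\lambda$ in place of $\lambda^{-1/2}$, by [DJN, Theorem 2].

### 2.3. The solution map

Let $\mathcal W_T=\{\zeta\in C([0,T];H^3):\zeta(0)=0\}$, and let $\nu_T$ be the law of the noise on this space. Put

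$$\mathcal X_T=C([0,T];H^1)\cap L^{\alpha+1}(0,T;C(M)).$$

Let $\mathcal O_T$ be the set of $(x,\zeta)\in H^1\times\mathcal W_T$ for which $u(t)=x+\int_0^tX(u)\,ds+\zeta(t)$ has a solution in $\mathcal X_T$. We write $\Phi_T(x,\zeta)=u(T)$. The following facts are standard.

**Lemma 2.4.**

(i) *The solution is unique, $\mathcal O_T$ is open, and $(x,\zeta)\mapsto u\in\mathcal X_T$ is of class $C^1$.*

(ii) *Let $(x,\zeta)\in\mathcal O_1$ and $\rho=\sup_{[0,1]}\|u\|_{H^1}+\|\zeta\|_{\mathcal W_1}$. For some $\theta>0$,*
$$\|u\|_{L^{\alpha+1}(0,1;C^\theta)}\le C(\rho+\rho^\alpha).\tag{2.2}$$
*Put $Y=C(1+\rho)^C$ with $C$ large. If $d=\|x'-x\|_{H^1}+\|\zeta'-\zeta\|_{\mathcal W_1}\le e^{-Y}$, then $(x',\zeta')\in\mathcal O_1$ and $\|u'-u\|_{\mathcal X_1}\le e^Yd$. If also $\zeta'=\zeta$, then $\|u'(1)-u(1)\|\le e^Y\|x'-x\|$.*

(iii) *If $x\in C^\infty$ and $\zeta\in C([0,1];C^\infty)$, then $u\in C([0,1];C^\infty)$. For $s\ge2$,*
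$$\sup_{[0,1]}\|u\|_{H^s}\le e^{Y^{(s)}}\max(1,\|x\|_{H^s}),\qquad Y^{(s)}=C_s\big(Y+\|\zeta\|_{C^{1/4}([0,1];H^{s+2})}\big).$$

(iv) *For every $x\in H^1$ the solution of (1.1) is almost surely global. For $r\ge1$,*
$$\mathbb E\,\mathcal V^r(u(t))\le e^{-\beta t}\mathcal V^r(x)+(Cr)^{Cr},\qquad \big\|\sup_{[0,1]}\mathcal V(u)\big\|_{L^r(\mathbb P)}\le(Cr)^C\mathcal V(x).\tag{2.3}$$
*For $\zeta=0$ the solution is global and $\mathcal V(u(t))-1\le e^{-2\beta t}(\mathcal V(x)-1)$.*

*Proof.* By [BGT], $\|e^{it\Delta}f\|_{L^p(0,1;L^q)}\lesssim\|f\|_{H^{1/p}}$ when $p>2$ and $1/p+1/q=1/2$. With the Sobolev embedding this gives
$$\|e^{it\Delta}f\|_{L^{\alpha+1}(0,1;C^\theta)}\lesssim\|f\|_{H^\sigma}$$
for some $\sigma<1$ and $\theta>0$. Also $\|F(u)\|_{H^\sigma}\lesssim\|u\|_{H^1}^\alpha$; see [BFZ1, Lemma 6.1]. Duhamel's formula for $u-\zeta$ gives (2.2).

On an interval of length $\tau$ we have
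$$\|f_1\cdots f_\alpha\|_{L^1H^1}\lesssim\tau^{2/(\alpha+1)}\prod_l\|f_l\|_{\mathcal X_\tau}.$$
The contraction principle therefore applies on intervals of length $c(1+\rho)^{-C}$, with smooth dependence on the data. Iteration gives (i) and the $\mathcal X_1$ bound. Gronwall's lemma gives the $L^2$ bound. It also gives (iii), since $\|F(u)\|_{H^s}\lesssim\|u\|_\infty^{\alpha-1}\|u\|_{H^s}$.

Global existence and the use of Itô's formula are justified in [BFZ1, Sections 5 and 6]. The drift of $\mathcal V^r$ is at most
$$-2\beta r\mathcal V^r+Cr^2\mathcal V^{r-2/(\alpha+1)},$$
and the martingale part of $\mathcal V$ has quadratic variation at most $C\mathcal V^2dt$. The Young and Burkholder inequalities yield (2.3). The case $\zeta=0$ follows from the mass and energy identities. ∎

In particular, (1.1) defines a Feller semigroup $P_t$ on $H^1$.

## 3. Statement of the main results

For a signed measure $m$ on $H^1$, let $\|m\|_*$ be the supremum of $|\int\varphi\,dm|$ over functions $\varphi$ which are bounded by $1$ and $1$-Lipschitz in $H^1$.

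**Theorem 3.1.** *Let Assumptions 2.1 and 2.2 hold, and let $\beta>0$. Then (1.1) has exactly one invariant probability measure $\mu$ on $H^1$. It satisfies $\mu(C^\infty)=1$, and there are $C,\gamma>0$ such that*
$$\|P_t(x,\cdot)-\mu\|_*\le C\,\mathcal V(x)\,e^{-t^\gamma},\qquad x\in H^1,\ t\ge0.$$

**Theorem 3.2.**

(i) *Every closed connected surface carries an open and dense set of smooth metrics with the following property. Let $\alpha$ and the noise satisfy Assumption 2.1. The conclusion of Theorem 3.1 holds for all $\beta>0$ in each of these cases:*

- *the set $\bigcap_j\{db_j=0\}$ contains no complete geodesic;*
- *this set has measure zero;*
- *$K<0$ and at least one $b_j$ is not constant.*

(ii) *For every smooth metric there is an open and dense set of $b\in C^\infty(M;\mathbb C)$ such that the conclusion holds with $\zeta=bW_1$, for all odd $\alpha\ge3$ and all $\beta>0$.*

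**Remark 3.3.** A nonconstant eigenfunction has a critical set of measure zero, so it is covered by (i). If the noise is constant in space, or is fixed by a nontrivial isometry, the equation has a proper invariant subspace, and we make no claim. We do not treat domains with boundary, multiplicative noise, or exponents other than odd integers, all of which the existence theory of [BFZ1] allows.

## 4. Compactness properties of the linearized equation

Given $u$, let $S(t,s)$ be the propagator on $L^2$ of
$$\partial_tw=i\Delta w-iF'(u)w.\tag{4.1}$$
It is invertible. Here
$$F'(u)w=\tfrac{\alpha+1}2|u|^{\alpha-1}w+q\bar w,\qquad q=\tfrac{\alpha-1}2|u|^{\alpha-3}u^2.$$

For $\eta\in\mathcal H_T=L^2(0,T;\ell^2)$ put $\iota\eta(t)=\sum_jb_j\int_0^t\eta_j$. The derivatives of $\Phi_T$ in $x$ and in the direction $\iota\eta$ are
$$J=e^{-\beta T}S(T,0),\qquad A\eta=\int_0^Te^{-\beta(T-t)}S(T,t)\sum_j\eta_j(t)b_j\,dt.$$

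The first lemma is a version of the compactness of the conjugate interaction used in [CXZ, LLS].

**Lemma 4.1.** *Let $u_n\to u$ in $L^{\alpha+1}(0,T;C(M))$ and $f_n\to0$ in $L^1(0,T;L^2)$. Suppose that*
$$\partial_tw_n=i\Delta w_n-iF'(u_n)w_n+f_n,\qquad w_n(0)\rightharpoonup0\text{ in }L^2.$$
*Then $\|w_n(T)\|-\|w_n(0)\|\to0$.*

*Proof.* By Gronwall's lemma we may assume $u_n=u$ and $f_n=0$. Then $w_n$ is bounded in $L^\infty L^2$ and $w_n(t)\rightharpoonup0$. Hence $\|w_n(t)\|_{H^{-1}}\to0$ for every $t$.

We have $\frac d{dt}\|w_n\|^2=2\operatorname{Im}\int q\bar w_n^2$, with $q\in L^1(0,T;C(M))$. By density it suffices to show that $\iint\phi w_n^2\to0$ for smooth $\phi$. Since $\Delta\Lambda^{-2}=\Lambda^{-2}-1$, integration by parts gives
$$\frac d{dt}\int\phi\,w_n\Lambda^{-2}w_n=-2i\int\phi\,w_n^2+O\big((1+\|u\|_\infty^{\alpha-1})\|w_n\|\|w_n\|_{H^{-1}}\big).$$
Integrate in time and use dominated convergence. ∎

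For an interval $I$, define the space of invisible data
$$\mathcal N(I)=\{w_0\in L^2:\ S(t,0)w_0=0\text{ on }\omega\text{ for all }t\in I\}.$$

**Lemma 4.2.** *If $u$ is continuous in space and time and $I$ has nonempty interior, then $\dim\mathcal N(I)<\infty$.*

*Proof.* Otherwise there are solutions $w_n$ of (4.1), vanishing on $I\times\omega$, with orthonormal data. Take $0\ne\chi\in C_c^\infty(\mathring I)$ and put $g_n=\chi w_n$. The functions $r_n=(i\partial_t+\Delta)g_n$ are bounded in $L^\infty L^2$ and have a common compact support.

The Fourier transform in time gives $(\Delta+\lambda)\hat g_n(\lambda)=\hat r_n(\lambda)$, and $\hat g_n(\lambda)$ vanishes on $\omega$. We use (2.1) for large positive $\lambda$ and the trivial resolvent bound for negative $\lambda$. This gives
$$\sup_n\int_{|\lambda|>L}\|\hat g_n(\lambda)\|^2d\lambda\to0\qquad\text{as }L\to\infty.$$
For $|\lambda|\le L$, the vectors $\hat g_n(\lambda)$ are uniformly bounded in $H^2$ and weakly null, so they tend to $0$ in $L^2$. Thus $g_n\to0$ in $L^2L^2$. This contradicts the bound $\|w_n(t)\|\ge c>0$ on $\operatorname{supp}\chi$. ∎

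We shall measure distances in the norms $\|\xi\|_\kappa=\|\xi\|+\kappa\|\xi\|_{H^1}$.

**Lemma 4.3.** *Let $u\in C([0,T];C^\infty)$, and suppose that $A$ has dense range in $L^2$. Then there is a bounded linear map $R:L^2\to\mathcal H_T$ such that, for all sufficiently small $\kappa>0$, the operator $J+AR$ has norm less than $e^{-\beta T/2}$ with respect to $\|\cdot\|_\kappa$.*

*Proof.* Fix $a\in(e^{-\beta T},e^{-\beta T/2})$. For $R=-A^*(AA^*+\lambda)^{-1}J$ we have $J+AR=B_\lambda J$, where $B_\lambda=\lambda(AA^*+\lambda)^{-1}$. These operators are contractions of $L^2$ and tend strongly to $0$ as $\lambda\downarrow0$.

Let $\lambda_n\downarrow0$, $\|\xi_n\|=1$ and $\xi_n\rightharpoonup\xi$. By Lemma 4.1,
$$\limsup\|B_{\lambda_n}J\xi_n\|\le\limsup\|J(\xi_n-\xi)\|\le e^{-\beta T}.$$
So we can fix $\lambda$ with $\|J+AR\|_{L^2\to L^2}\le a$.

Next, $\|J\xi\|_{H^1}\le a\|\xi\|_{H^1}+C\|\xi\|$ for some $C$. Otherwise there are $\xi_n$ with $\|\xi_n\|_{H^1}=1$, $\|\xi_n\|\to0$ and $\|J\xi_n\|_{H^1}>a$. The commutator $[\Lambda,F'(u)]$ is bounded on $L^2$. Lemma 4.1 therefore applies to $\Lambda S(t,0)\xi_n$ and gives $\|J\xi_n\|_{H^1}\to e^{-\beta T}$, a contradiction.

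Since $AR$ maps $L^2$ boundedly into $H^1$, we conclude that $\|(J+AR)\xi\|_\kappa\le(a+C\kappa)\|\xi\|_\kappa$. ∎

## 5. Existence of a smooth invariant measure

**Lemma 5.1.** *For every even integer $s\ge2$ and every $L>0$ there is $D\ge1$ with the following property. Every spatially smooth solution on $[0,1]$ with $Y^{(s)}\le L$ and $\|x\|_{H^s}\ge D$ satisfies $\|u(1)\|_{H^s}\le e^{-\beta/2}\|x\|_{H^s}$.*

*Proof.* Consider solutions $u_n$ with $Y^{(s)}\le L$ and $D_n=\|x_n\|_{H^s}\to\infty$. It suffices to show that $\|u_n(1)\|_{H^s}/D_n\to e^{-\beta}$ along a subsequence.

The $u_n$ are bounded in $L^\infty H^1\cap L^{\alpha+1}C^\theta$ and equicontinuous in $H^{-1}$. A subsequence thus converges in $C([0,1];L^2)$, and by interpolation in $L^{\alpha+1}(0,1;C(M))$. Moreover $\|u_n\|_{L^\infty H^s}\le e^LD_n$.

Put $w_n=e^{\beta t}\Lambda^s(u_n-\zeta_n)/D_n$. Then $\|w_n(0)\|=1$ and $w_n(0)\rightharpoonup0$. In the equation for $w_n$, the terms containing $\zeta_n$ are $O(D_n^{-1})$ in $L^1L^2$. By Lemma 4.1, it remains to prove
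$$\|\Lambda^sF(u_n)-F'(u_n)\Lambda^su_n\|_{L^1L^2}=o(D_n).$$

This expression is bounded pointwise by a sum of products $\prod_{l=1}^\alpha|\nabla^{j_l}u_n|$, with $m=\sum j_l\le s$ and every $j_l<s$. We use Hölder's inequality and the Gagliardo–Nirenberg inequality
$$\|\nabla^jf\|_{L^{2s/j}}\lesssim\|f\|_\infty^{1-j/s}\|f\|_{H^s}^{j/s}.$$
They bound each product by $CD_n^{m/s}$ in $L^1L^2$. This suffices if $m<s$.

If $m=s$, some factor has $0<j_l<s$. In that factor write $u_n=e^{\varepsilon\Delta}u_n+(1-e^{\varepsilon\Delta})u_n$. The first part is bounded in $H^s$ for fixed $\varepsilon$, so it contributes $o(D_n)$. The second has supremum at most $C\varepsilon^{\theta/2}\|u_n\|_{C^\theta}$, so it contributes at most $C\varepsilon^{\theta/(2s)}D_n$. Let $\varepsilon\to0$. ∎

**Proposition 5.2.** *There is an invariant measure $\mu$ with $\mu(C^\infty)=1$, under which $\mathcal V$ has all moments, and with the following property. Let $U\subset H^1$ be open with $\mu(U)>0$, and let $T>0$. For independent solutions starting at $x$ and $x'$, let $\tau$ be the first $n\ge0$ such that both are in $U$ at time $nT$. Then, for some $C,c_1>0$ independent of $x,x'$,*
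$$\mathbb P(\tau>m)\le Ce^{-c_1m}\big(\mathcal V(x)+\mathcal V(x')\big).\tag{5.1}$$

*Proof.* Start from $u(0)=0$ and take $s,L,D$ as in Lemma 5.1. Let $Y_k$ be the quantity $Y^{(s)}$ for the interval $[k,k+1]$. By (2.3), $\sup_k\mathbb EY_k^2<\infty$. Put
$$\ell_k=\log^+\big(e^{-L}\|u(k)\|_{H^s}/D\big).$$
Always $\ell_{k+1}\le\ell_k+Y_k$. If $Y_k\le L$, then $\ell_{k+1}\le(\ell_k-\beta/2)^+$. This follows from Lemma 5.1 when $\|u(k)\|_{H^s}\ge D$, and from Lemma 2.4(iii) otherwise. Hence
$$\ell_{k+1}-\ell_k\le-\tfrac\beta2\mathbf 1_{\{\ell_k\ge\beta/2\}}+(Y_k+\tfrac\beta2)\mathbf 1_{\{Y_k>L\}}.$$
Summing and taking expectations gives $\frac1n\sum_{k<n}\mathbb P(\ell_k\ge\beta/2)\le C_s/L$.

Since $s$ and $L$ are arbitrary, the measures $\frac1n\sum_{k<n}P_k(0,\cdot)$ are tight in $C^\infty$. Any limit $\mu_1$ is invariant under $P_1$. Then $\mu=\int_0^1\mu_1P_t\,dt$ is invariant under the semigroup and is carried by $C^\infty$. Its moments are finite by (2.3).

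If $\mu(U)>0$, the construction and the Feller property give $t_0$ with $P_{t_0}(0,U)>0$. Thus $P_{t_0}(\cdot,U)$ is bounded below on a ball around $0$. The unforced flow takes any set $\{\mathcal V\le L\}$ into half of that ball at all large times. Small noise paths have positive probability, so Lemma 2.4(ii) yields
$$\inf_{\mathcal V(x)\le L}P_t(x,U)>0\qquad\text{for all large }t.$$
Together with the geometric drift in (2.3), this gives (5.1) by the usual Foster–Lyapunov argument [MT, Chapter 15]. ∎

From now on $\mu$ denotes this measure.

## 6. Brackets and curvature

Call a path $\zeta$ *rough* if it has two properties.

- It is continuous with values in the closed span of the $b_j$ in $C^\infty$.
- For every rational $t\ge0$, each $b_j$ is a limit point in $C^\infty$ of $\varepsilon^{-1/2}(\zeta(t+\varepsilon)-\zeta(t))$ as $\varepsilon\downarrow0$.

Almost every path is rough. Indeed, the rescaled increment lies in a given neighbourhood of $b_j$ with a positive probability independent of $\varepsilon$, and Blumenthal's zero-one law applies.

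**Proposition 6.1.** *Let $u\in C([0,T];C^\infty)$ be a solution driven by a rough path. Let $p\in C([0,T];L^2)$ solve $\partial_tp=-DX(u)^*p$. If $\langle p(t),b_j\rangle=0$ for all $t$ and $j$, then $p(t)=0$ on $\omega$ for all $t$.*

### 6.1. A Lie algebra annihilated by $p$

Let $\mathcal P$ be the space of polynomial vector fields on $C^\infty$, that is, finite sums of continuous real-multilinear maps restricted to the diagonal. Its bracket is $[Q,Q']=DQ'\,Q-DQ\,Q'$.

We say that $Q_n\to Q$ if the degrees are bounded and $Q_n(v)\to Q(v)$ in $C^\infty$ for every $v$. Polynomial interpolation then gives $[Q_n,Q']\to[Q,Q']$. Define the linear spaces
$$\mathcal Z=\{Q\in\mathcal P:\langle p(t),Q(u(t))\rangle=0\text{ for all }t\},\qquad \mathfrak g=\{Q\in\mathcal Z:[Q,\mathcal Z]\subset\mathcal Z\}.$$

**Lemma 6.2.** *The space $\mathfrak g$ is a Lie algebra. It is closed under limits, contains every $b_j$, and satisfies $[X,\mathfrak g]\subset\mathfrak g$.*

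*Proof.* Let $Q\in\mathcal Z$, and let $t<T$ be rational. Choose $\varepsilon\downarrow0$ along which the rescaled increments converge to $b_j$. Since $p\in C^1([0,T];H^{-2})$ and $u-\zeta\in C^1([0,T];C^\infty)$,
$$0=\big\langle p(t),DQ(u(t))(\zeta(t+\varepsilon)-\zeta(t))\big\rangle+O(\varepsilon).$$
Divide by $\sqrt\varepsilon$ and use continuity in $t$. This gives $[b_j,Q]\in\mathcal Z$.

By iteration and Taylor's formula, $\langle p(t),Q(u(t)+z)\rangle=0$ for every $z$ in the closed span of the $b_j$. Take $z=\zeta(t_0)-\zeta(t)$ and differentiate at $t=t_0$. This gives $[X,Q]\in\mathcal Z$.

Thus $\operatorname{ad}b_j$ and $\operatorname{ad}X$ preserve $\mathcal Z$. The assertions follow from the Jacobi identity and the closedness of $\mathcal Z$. ∎

### 6.2. Proof of Proposition 6.1

Fix $b=b_j$ with $j\in\mathcal I$. On $M_b=\{b\neq0\}$ put $e=b/|b|$, and write $\nabla e=i\Theta e$. The real vector field $\Theta$ is locally a gradient. Identifying functions with constant vector fields, set
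$$\mathcal A=\{f\in C_c^\infty(M_b;\mathbb R):fe\in\mathfrak g,\ ife\in\mathfrak g\},$$
$$\mathcal D=\{\psi(|b|^2):\psi\in C_c^\infty((0,\infty);\mathbb R)\}.$$
For each compact subset of $M_b$, some $\chi\in\mathcal D$ equals $1$ near it.

**Step 1: $\mathcal D\subset\mathcal A$.** Let $v\in\mathfrak g$ be constant. Bracketing $[v,X]$ with $b$ exactly $\alpha-1$ times shows that $-iF'(b)v\in\mathfrak g$. Put $r=|b|^{\alpha-1}$. For real $g$,
$$-iF'(b)(gb)=-i\alpha\,rgb,\qquad -iF'(b)(igb)=rgb.$$
Hence $r^{2k}b$ and $ir^{2k+1}b$ belong to $\mathfrak g$ for all $k\ge0$. Polynomials are dense in $C^\infty$ of a compact interval. Therefore $\psi(r^2)b$ and $i\psi(r^2)rb$ belong to $\mathfrak g$ for all smooth real $\psi$. These include $\chi e$ and $i\chi e$ for every $\chi\in\mathcal D$.

**Step 2: products and $\mathfrak{sl}(2,\mathbb R)$.** For $f\in C_c^\infty(M_b;\mathbb R)$ and a polynomial vector field $h$ on $\mathbb C=\mathbb R^2$, put
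$$Q[f,h](v)=f\,e\,h(\bar ev).$$
Then
$$\big[Q[f,h],Q[f',h']\big]=Q[ff',[h,h']].\tag{6.1}$$

Let $\mathfrak h_d$ be the space of Hamiltonian vector fields on $\mathbb R^2$ whose Hamiltonians are homogeneous polynomials of degree $d$. Then $\mathfrak h_2=\mathfrak{sl}(2,\mathbb R)$, and $\mathfrak h_d$ is its irreducible module of dimension $d+1$. The suitably normalized Casimir element acts on $\mathfrak h_d$ as the scalar $d(d+2)$.

The field $N(z)=-iF(z)$ belongs to $\mathfrak h_{\alpha+1}$. Let $f_l\in\mathcal A$ and $c_l\in\mathbb C$. Bracketing $X$ with the constants $c_lf_le$, and using $F(ez)=eF(z)$, we obtain
$$Q[f_1\cdots f_k,\ \partial_{c_1}\cdots\partial_{c_k}N]\in\mathfrak g,\qquad 2\le k\le\alpha.$$
Unneeded factors $f_l$ can be taken to be cutoffs from $\mathcal D$.

For $k=\alpha$ the derivatives span $\mathbb C$, so $\mathcal A$ is an algebra. For $k=\alpha-1$ their Hamiltonians include, up to a constant factor, all rotations of $\alpha z_1^2+z_2^2$. These span the quadratic forms, because $\alpha>1$. Therefore
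$$Q[f,h]\in\mathfrak g\qquad\text{for all }f\in\mathcal A,\ h\in\mathfrak h_2.\tag{6.2}$$

**Step 3: the Laplacian.** For $f\in\mathcal A$ and $c\in\mathbb C$, the algebra $\mathfrak g$ contains
$$[cfe,X]=(i\Delta-\beta)(cfe)+Q[f,\partial_cN].\tag{6.3}$$
The first term is a sum of fields $Q[g,h]$ with $h\in\mathfrak h_1$ and $\operatorname{supp}g\subset\operatorname{supp}f$. In the second term, $\partial_cN\in\mathfrak h_\alpha$.

Choose $\chi\in\mathcal D$ equal to $1$ on $\operatorname{supp}f$. By (6.1) and (6.2), brackets with the fields $Q[\chi,h]$, $h\in\mathfrak h_2$, apply the Casimir element to (6.3) within $\mathfrak g$. This multiplies the two terms by the distinct numbers $3$ and $\alpha(\alpha+2)$. So each term belongs to $\mathfrak g$, and $\Delta(fe)\in\mathfrak g$.

Write $\Delta(fe)=(g_1+ig_2)e$ with $g_1,g_2$ real. Products of elements of $\mathfrak{sl}(2,\mathbb R)$ span all real $2\times2$ matrices. By (6.1) and (6.2) again, $g_1,g_2\in\mathcal A$. Explicitly,
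$$\Delta f-|\Theta|^2f\in\mathcal A,\qquad 2\Theta\cdot\nabla f+f\operatorname{div}\Theta\in\mathcal A.\tag{6.4}$$

Now set
$$\mathcal B=\{g\in C^\infty(M_b;\mathbb R):\chi g\in\mathcal A\text{ for all }\chi\in\mathcal D\}.$$
This is an algebra containing $1$ and $|b|^2$. By polynomial approximation it is stable under composition with smooth functions $\mathbb R\to\mathbb R$.

Given $g\in\mathcal B$ and $\chi\in\mathcal D$, apply (6.4) to $f=\tilde\chi g$, where $\tilde\chi\in\mathcal D$ equals $1$ near $\operatorname{supp}\chi$, and multiply by $\chi$. This shows that both operators in (6.4) preserve $\mathcal B$. The choice $g=1$ gives $|\Theta|^2,\operatorname{div}\Theta\in\mathcal B$. Hence $\mathcal B$ is stable under $\Delta$ and $\Theta\cdot\nabla$. It is also stable under
$$(g,g')\mapsto\nabla g\cdot\nabla g'=\tfrac12\big(\Delta(gg')-g\Delta g'-g'\Delta g\big).$$

**Step 4: the curvature.** Let $G$ be either $\nabla|b|^2$ or $\Theta$. In both cases $|G|^2$ and $\operatorname{div}G$ belong to $\mathcal B$, and $G\cdot\nabla$ preserves $\mathcal B$. On $\{G\ne0\}$ we have
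$$K=\tfrac12\Delta\log|G|^2-G\cdot\nabla\Big(\frac{\operatorname{div}G}{|G|^2}\Big)-\frac{(\operatorname{div}G)^2}{|G|^2}.\tag{6.5}$$

To see this, put $n=G/|G|$. The Ricci identity gives
$$\operatorname{div}(\nabla_nn-n\operatorname{div}n)=K+\operatorname{tr}\big((\nabla n)^2\big)-(\operatorname{tr}\nabla n)^2=K,$$
because $\nabla n$ has rank at most one. Since $G$ is locally a gradient, $\nabla_GG=|G|\nabla|G|$. It follows that
$$\nabla_nn-n\operatorname{div}n=\nabla\log|G|-|G|^{-2}G\operatorname{div}G,$$
which proves (6.5).

Consider the functions $g\in C^\infty(M;\mathbb R)$ such that $\psi(|G|^2)g\in\mathcal B$ for all real $\psi\in C_c^\infty(0,\infty)$. They form an algebra containing $1$ and $|b|^2$. Inserting a larger cutoff shows that this algebra is stable under $\Delta$. It contains $K$: in (6.5), replace $\log t$ and $1/t$ by smooth functions which agree with them near $\operatorname{supp}\psi$. Hence it contains every polynomial in the components of
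$$\Psi=(\Delta^kK,\ \Delta^k|b|^2)_{k\ge0}:M\to\mathbb R^{\mathbb N}.$$

**Step 5: conclusion.** Fix $t$, $\chi\in\mathcal D$ and $\psi$, and put $\phi=\overline{p(t)}\,e\,\chi\,\psi(|G|^2)$. By Step 4, $\int\phi g=0$ for every polynomial $g$ in $\Psi$. By the Stone–Weierstrass theorem, the image of the measure $\phi\,d\mathrm{vol}$ under $\Psi$ vanishes.

By Assumption 2.2(i), $\Psi$ is injective on a set $M'$ of full measure. For compact $E\subset M'$, the set $\Psi^{-1}(\Psi(E))$ differs from $E$ by a null set. So $\int_E\phi=0$, and therefore $\phi=0$.

Varying $\chi$, $\psi$ and $G$, we find that $p(t)=0$ almost everywhere on $\{b\ne0,\ db\ne0\}$. The set $\{b=0,\ db\neq0\}$ is null. Taking the union over $j\in\mathcal I$ finishes the proof. ∎

## 7. Unique continuation along stationary solutions

Let $(u(t))_{t\in\mathbb R}$ be a stationary solution with marginal $\mu$. Almost surely $u\in C(\mathbb R;C^\infty)$. Its past $(u(t))_{t\le0}$ is independent of the noise increments after time $0$.

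**Proposition 7.1.** *Almost surely, $\mathcal N([0,T])=\{0\}$ for all sufficiently large $T$.*

*Proof.* For compact $I$, the space $\mathcal N(I)$ is the kernel of $\int_IS(t,0)^*\mathbf 1_\omega S(t,0)\,dt$. By taking strong limits, the orthogonal projection onto $\mathcal N(I)$ is strongly measurable for every interval $I$.

**Step 1: the past determines the invisible solutions.** The numbers $\dim\mathcal N((-\infty,n])$, $n\in\mathbb Z$, are finite by Lemma 4.2 and nonincreasing in $n$. They all have the same law, by stationarity and the invertibility of $S(n,0)$. Hence they are almost surely equal. The same reasoning applies to $\dim\mathcal N([n,\infty))$. Therefore
$$\mathcal N((-\infty,0])=\mathcal N(\mathbb R)=\mathcal N([0,\infty))\qquad\text{almost surely}.\tag{7.1}$$

**Step 2: the future noise can be switched off.** Fix $\xi\in L^2$, and let $w_0$ be its projection onto $\mathcal N((-\infty,0])$. The pair $(u(0),w_0)$ is independent of the future noise. By (7.1) and Fubini's theorem, almost every value $(x,w_0)$ of this pair has the following property. For almost every $\zeta$, the solution of (4.1) with datum $w_0$, along the trajectory starting at $x$, vanishes on $[0,\infty)\times\omega$.

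The zero path belongs to the support of $\nu_T$ for every $T$. By Lemma 2.4 and Gronwall's lemma, the linearized solution depends continuously on $\zeta$ near that path. So the same property holds for $\zeta=0$.

**Step 3: scattering.** For $\zeta=0$, Lemma 2.4(iv) and (2.2) give $\int_0^\infty\|u\|_\infty^{\alpha-1}dt<\infty$. Thus $e^{-it\Delta}w(t)$ converges in $L^2$ to some $w_+$, with $\|w_+\|\ge c\|w_0\|$ and $c>0$. Since $w(t)$ vanishes on $\omega$,
$$\|e^{it\Delta}w_+\|_{L^2(\omega)}\to0.$$
Multiply by $e^{i\lambda t}$ and average in time. We find that the projection of $w_+$ onto each eigenspace $\ker(\Delta+\lambda)$ vanishes on $\omega$. On a connected manifold, an eigenfunction vanishing on a nonempty open set is zero [Ar]. Hence $w_+=0$ and $w_0=0$.

Letting $\xi$ run through a basis shows that $\mathcal N([0,\infty))=\{0\}$ almost surely. The finite-dimensional spaces $\mathcal N([0,T])$ decrease to this space, so they are eventually trivial. ∎

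**Corollary 7.2.** *Under $\mu\otimes\nu_T$, the probability that $A$ has dense range in $L^2$ tends to $1$ as $T\to\infty$.*

*Proof.* Suppose that $A^*p_T=0$. Then $p(t)=e^{-\beta(T-t)}S(T,t)^*p_T$ is orthogonal to every $b_j$ and solves
$$\partial_tp=-DX(u)^*p=i\Delta p+\beta p-F'(u)(ip).$$
The function $w=e^{-\beta t}ip$ solves (4.1). If the path is rough, Proposition 6.1 gives $w(0)\in\mathcal N([0,T])$. So $p_T=0$ whenever this space is trivial. ∎

## 8. Uniqueness of the invariant measure and mixing

### 8.1. Coupling on one block

For an integer $T$, let $\bar Y$ be the sum of the quantities $Y$ of Lemma 2.4 over the unit subintervals of $[0,T]$. That lemma gives
$$\|\Phi_T(x+\xi,\zeta)-\Phi_T(x,\zeta)\|_\kappa\le e^{\bar Y}\|\xi\|_\kappa\qquad\text{if }\|\xi\|_\kappa\le\kappa e^{-\bar Y}.\tag{8.1}$$

Put $\mathbb Q=\mu\otimes\nu_T$. By stationarity, $\|\bar Y\|_{L^2(\mathbb Q)}\le C_*T$ with $C_*$ independent of $T$. Fix $\varepsilon_0>0$ with $(C_*+\beta)\sqrt{\varepsilon_0}\le\beta/32$. Then fix $T$ such that the probability in Corollary 7.2 exceeds $1-\varepsilon_0$, and set $c=\beta T/2$.

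Consider the set of $(x,\zeta)\in\mathcal O_T$ at which $J+AR$ has $\kappa$-norm less than $e^{-c}$ for some bounded $R:L^2\to\mathcal H_T$. This set is open. By Lemma 4.3 and Fatou's lemma, its $\mathbb Q$-measure exceeds $1-\varepsilon_0$ for some $\kappa$, which we fix. Choose a compact subset $\mathcal K$ of it with $\mathbb Q(\mathcal K)>1-\varepsilon_0$.

Since $\Phi_T$ is $C^1$, there are open sets $O_1,\dots,O_N$ covering $\mathcal K$, operators $R_1,\dots,R_N$, and $\delta_0\in(0,\kappa]$ such that
$$\|\Phi_T(x+\xi,\zeta+\iota R_l\xi)-\Phi_T(x,\zeta)\|_\kappa\le e^{-c}\|\xi\|_\kappa$$
for $(x,\zeta)\in O_l$ and $\|\xi\|_\kappa\le\delta_0$.

Choose Lipschitz functions $\varphi_l\ge0$ on $H^1\times\mathcal W_T$ which vanish outside $O_l$, and whose sum is at most $1$ and equals $1$ on $\mathcal K$. Put $\varphi_0=1-\sum_{l\ge1}\varphi_l$ and $R_0=0$. Given $(x,\zeta)$, draw an index $I$ with probabilities $\varphi_l(x,\zeta)$, and set
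$$Z=(\bar Y+c)\mathbf 1_{\{I=0\}}.$$
Using (8.1) when $I=0$, we obtain in all cases
$$\|\Phi_T(x+\xi,\zeta+\iota R_I\xi)-\Phi_T(x,\zeta)\|_\kappa\le e^{Z-c}\|\xi\|_\kappa\qquad\text{if }e^Z\|\xi\|_\kappa\le\delta_0.\tag{8.2}$$
When $(x,\zeta)$ has law $\mathbb Q$, the Cauchy–Schwarz inequality gives
$$\mathbb EZ\le c/16.\tag{8.3}$$

Now fix $x$ and $\xi$, and let $\zeta$ have law $\nu_T$. The shifted path $\tilde\zeta=\zeta+\iota R_I\xi$ has density
$$\varrho(\zeta)=\sum_l\varphi_l(x,\zeta-\iota R_l\xi)\,\varrho_l(\zeta)$$
with respect to $\nu_T$. Here $\varrho_l$ is the Cameron–Martin density of the deterministic shift $\iota R_l\xi$, so $\|\varrho_l-1\|_{L^1}\le\|R_l\xi\|_{\mathcal H_T}$. The $\varphi_l$ are Lipschitz and sum to $1$. Hence $\|\varrho-1\|_{L^1}\le C\|\xi\|_\kappa$.

Keep $\tilde\zeta$ with probability $\min(1,1/\varrho(\tilde\zeta))$. Otherwise *correct* it, by resampling from the normalization of $(1-\varrho)^+\nu_T$. The resulting path has law exactly $\nu_T$, and
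$$\mathbb P(\text{correction})\le C\|\xi\|_\kappa.\tag{8.4}$$
The construction is measurable in $(x,\xi)$.

### 8.2. Proof of uniqueness

Let $x_k=u(kT)$ be a reference solution, with variables $Z_k$ drawn on successive blocks. Set
$$\sigma_*=\inf\{n\ge1:Z_0+\dots+Z_{n-1}>cn/2\}.$$
If $x_0$ has law $\mu$, then $(Z_k)$ is stationary. The maximal ergodic inequality and (8.3) give $\mathbb P(\sigma_*<\infty)\le1/8$. So we can fix $x_*\in\operatorname{supp}\mu$ such that the same bound holds for $x_0=x_*$.

Let $U$ be the open ball of radius $\delta\le e^{-c}\delta_0$ around $x_*$ in the norm $\|\cdot\|_\kappa$. Start two further solutions at $y,y'\in U$. On each block, couple both to the reference solution as in Section 8.1, using the same index $I$. Each is a Markov chain with kernel $P_T$ for the joint filtration.

Let $\sigma$ be the minimum of $\sigma_*$ and the end of the first block in which a correction occurs. By (8.2) and induction, at every step $n<\sigma$ both solutions are within $\delta e^{-cn/2}$ of $x_n$. By (8.4), we can fix $\delta$ so small that
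$$\mathbb P(\sigma<\infty)\le\tfrac12,\qquad\mathbb P(m<\sigma<\infty)\le\mathbb P(m<\sigma_*<\infty)+Ce^{-cm/2}.$$

Put
$$d_n(y,y')=\|P_{nT}(y,\cdot)-P_{nT}(y',\cdot)\|_*,\qquad D_n=\sup_{k\ge n}\ \sup_{y,y'\in U}d_k(y,y')\le2.$$
For arbitrary $y,y'\in H^1$ and $m\le n$, the Markov property and (5.1) give
$$d_n(y,y')\le D_{n-m}+Ce^{-c_1m}\big(\mathcal V(y)+\mathcal V(y')\big).\tag{8.5}$$

For $y,y'\in U$, split according to the events $\{\sigma=\infty\}$, $\{m<\sigma<\infty\}$ and $\{\sigma\le m\}$. On the last event apply (8.5) at time $\sigma$. By (2.3), the expectation of $\mathcal V$ at that time, restricted to this event, is at most $Cm$. For $n\ge2m$ we obtain
$$D_n\le\tfrac12D_{n-2m}+g(m),\qquad g(m)=2\,\mathbb P(m<\sigma_*<\infty)+Ce^{-c_2m},$$
with $c_2>0$. Iteration gives
$$D_n\le2^{1-\lfloor n/(2m)\rfloor}+2g(m).\tag{8.6}$$
Since $g(m)\to0$, we have $D_n\to0$.

Write $t=nT+t'$ with $0\le t'<T$, and integrate (8.5) against $P_{t'}(x,\cdot)\otimes\mu$. This yields
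$$\|P_t(x,\cdot)-\mu\|_*\le D_{\lfloor n/2\rfloor}+Ce^{-c_1n/2}\mathcal V(x).\tag{8.7}$$
Thus $P_t(x,\cdot)\to\mu$ for every $x$. By dominated convergence, every invariant probability measure equals $\mu$.

### 8.3. Proof of the rate

It remains to estimate $g(m)$. Let $z(x)=\int(\bar Y+c)\varphi_0\,d\nu_T$. By Lemma 2.4, $z$ is continuous on $H^1$ and $z\le C\mathcal V^a$ for some $a\ge1$. By (8.3), $\int z\,d\mu\le c/16$.

By (8.7) and the uniform integrability supplied by (2.3), $P_tz\to\int z\,d\mu$ uniformly on each set $\{\mathcal V\le L\}$. Also $P_tz\le C\mathcal V^a$ for all $t$. So for every $L$ there is an integer $k_0$ with
$$P_{k_0T}z\le\frac c8+\frac CL\mathcal V^{a+1},\tag{8.8}$$
where $C$ does not depend on $L$.

Consider the reference chain from $x_*$, and let $\mathcal F_k$ be generated by its first $k$ blocks. For $k\ge k_0$,
$$Z_k=P_{k_0T}z(x_{k-k_0})+\sum_{l=0}^{k_0}\big(\mathbb E[Z_k|\mathcal F_{k+1-l}]-\mathbb E[Z_k|\mathcal F_{k-l}]\big).$$
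For each $l$, the terms in parentheses are martingale differences in $k$. Moreover, the drift inequality in (2.3) gives
$$(1-e^{-\beta})\sum_{k<n}\mathcal V^{a+1}(x_k)\le\mathcal V^{a+1}(x_*)+Cn+\mathcal M_n,$$
where $\mathcal M_n$ is a martingale. By (2.3), all these martingale differences have $L^r$ norm at most $(Cr)^C$.

Choose $L$ large in (8.8), and apply Burkholder's inequality, whose constant is $O(r)$. We get
$$\sum_{k<n}Z_k\le\frac{cn}4+\Xi_n,\qquad\|\Xi_n\|_{L^r}\le(Cr)^C\sqrt n\quad(r\ge2).$$
Markov's inequality, with $r$ a small power of $n$, gives $\mathbb P(\sigma_*=n)\le Ce^{-n^{\gamma_1}}$ for some $\gamma_1>0$. Hence $g(m)\le Ce^{-m^{\gamma_1/2}}$. Take $m=\lfloor\sqrt n\rfloor$ in (8.6) and use (8.7). This completes the proof of Theorem 3.1. ∎

## Appendix A. Proof of Theorem 3.2

For a real function $f$, put $\Psi_f=(\Delta f,\dots,\Delta^5f):M\to\mathbb R^5$.

**Lemma A.1.** *The map $\Psi_K$ is an embedding for an open and dense set of smooth metrics. For a fixed metric, $\Psi_{|b|^2}$ is an embedding for an open and dense set of $b\in C^\infty(M;\mathbb C)$.*

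*Proof.* Embeddings form an open set, so only density needs proof.

Vary the metric in its conformal class, by a factor $e^{2\phi}$. The curvature becomes $e^{-2\phi}(K-\Delta\phi)$ and the Laplacian becomes $e^{-2\phi}\Delta$. Fix $y\in M$ and order the components of the $1$-jet of $\Psi_K$ as
$$\Delta K(y),\ d\Delta K(y),\ \Delta^2K(y),\ \dots,\ d\Delta^5K(y).$$
A perturbation $\phi$ vanishing to order $2k+2$ at $y$ changes $\Delta^kK(y)$ by the arbitrary amount $-\Delta^{k+1}\phi(y)$. One vanishing to order $2k+3$ changes $d\Delta^kK(y)$ by the arbitrary covector $-d\Delta^{k+1}\phi(y)$. Neither changes the earlier components. Thus the $1$-jet of $\Psi_K$ depends submersively on the $13$-jet of the conformal factor.

The jets at which $d\Psi_K$ has rank less than two therefore form finitely many submanifolds of codimension at least $4>\dim M$. The pairs of jets giving equal values of $\Psi_K$ have codimension $5>2\dim M$. By the jet and multijet transversality theorems [GG, Chapter II, §4], a dense set of conformal factors avoids both.

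For profiles, the jets with $b(y)=0$ and $\det db(y)=0$ have codimension at least three, so they are generically avoided. At any other jet, the variation $2\operatorname{Re}(\bar b\,\delta b)$ of $|b|^2$ realizes every real jet vanishing at $y$. This is clear if $b(y)\ne0$. Otherwise it follows by using $(\operatorname{Re}b,\operatorname{Im}b)$ as coordinates. So the $1$-jet of $\Psi_{|b|^2}$ depends submersively on the jet of $b$, and the same argument applies. ∎

If $\Psi_K$ is an embedding, Assumption 2.2(i) holds with $\mathcal I$ the set of all indices. Remark 2.3 gives Assumption 2.2(ii) in the three cases of Theorem 3.2(i).

If $\Psi_{|b|^2}$ is an embedding, Assumption 2.2(i) holds for $b$. At a density point of $\{db=0\}$ all derivatives of $b$ of positive order vanish, so $d\Psi_{|b|^2}$ would vanish there. Hence this set is null, and Remark 2.3(a) applies. This proves Theorem 3.2(ii). ∎
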